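\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\F{\mathbb F}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}\def\fh{\mathfrak h}\def\ft{\mathfrak t}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\U{\mathrm U}
\def\BB{\mathrm{BB}}\def\NT{\mathrm{NT}}\def\KM{\mathrm{KM}}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\End}{End}
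\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Derivatives and diagonal cycles]{Derivatives of Rankin--Selberg $L$-functions and heights of diagonal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a self-dual pair $(f,\chi)$ of root number $-1$, where $f$ is a newform of weight $2k\geq2$ and $\chi$ is an imaginary quadratic Hecke character of infinity type $(2t,0)$. Generalized Heegner cycles exist only for $t\leq k-1$. We prove a Gross--Zagier formula in the whole remaining range $t\geq k$. The central derivative of $L(f,\chi,s)$ is an explicit positive multiple of the Beilinson--Bloch height of a cycle on a product of three Kuga--Sato varieties. The level, the nebentypus, the parity of the weight, the conductor and the discriminant are arbitrary.
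\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $K$ be an imaginary quadratic field of discriminant $D$. Let $f$ be a newform of weight $2k\geq2$, of any level and nebentypus, and let $\chi$ be a Hecke character of $K$ of infinity type $(2t,0)$ and any conductor. Odd weights are allowed, so $k,t\in\frac12\Z$. We suppose that the pair is self-dual: in the unitary normalization, the central character of $f$ is inverse to $\chi|_{\A^\times}$. Then $t-k\in\Z$, and the Rankin--Selberg $L$-function $L(f,\chi,s)$, taken with all its finite Euler factors, has center $s=k+t$. Our only hypothesis is that
\begin{equation}\label{hyp}
t\geq k\quad\text{and the root number of $L(f,\chi,s)$ is $-1$.}
\end{equation}
For example, \eqref{hyp} holds for every unramified $\chi$ with $t\geq k$ if $f$ has trivial nebentypus and its level is a prime inert in $K$.

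Condition \eqref{hyp} singles out a \emph{definite} quaternion algebra $B\supset K$. The pair $(f,\chi)$ gives a space $\sigma$ of automorphic forms on the unitary group of $B$. To $\xi\in\sigma$ and a Schwartz function $\phi$ on $B(\A_f)$ we attach an algebraic cycle $\Delta_{\xi,\phi}$.

\begin{theorem}\label{thm:intro}
Assume \eqref{hyp}. For all $\xi$ and $\phi$,
\[
\cZ(\xi,\phi)\,L'(f,\chi,k+t)=
\frac{2^{4t+3}\pi^{2t+3}(2k-1)\,h\,d\,(f_1,f_1)(f_2,f_2)}{3\,(t-k)!\,(k+t-1)!\,u\,|D|^{1/2}}\,
\langle\Delta_{\xi,\phi},\Delta_{\xi,\phi}\rangle^{\BB}.
\]
Here $h$ is the class number of $K$, $2u$ is its number of roots of unity, and $\cZ(\xi,\phi)$ is the normalized zeta integral \eqref{zeta}, which involves only finitely many primes. One can choose $\xi$ and $\phi$ with $\cZ(\xi,\phi)>0$.
\end{theorem}

The cycle $\Delta_{\xi,\phi}$ is homologically trivial of codimension $k+t$ on
\[
X=W_{2k-2}\times W_{k+t-2}\times W_{t-k},
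\]
a smooth projective variety over $K$ of dimension $2k+2t-1$. The $W_r$ are Kuga--Sato varieties over a modular curve, and $d$ is the degree of the Hodge bundle on that curve. The forms $f_1,f_2$ are theta series of weights $k+t$ and $t-k+2$, attached to a factorization $\chi=\psi_1\psi_2$. Their Petersson norms are taken for the measure of total mass one. Through $f_1$ and $f_2$, the last two factors of $X$ carry the motive of $\chi$. The cycle is the image of a diagonal under Hecke correspondences, and it has algebraic coefficients when $\xi$ and $\phi$ take algebraic values.

For $t\leq k-1$, formulas for the central derivative are due to Gross--Zagier \cite{GZ} and Yuan--Zhang--Zhang \cite{YZZ} when $k=1$, and to Zhang \cite{Zh} and Qiu \cite{Qiu} when $t=0$. Lilienfeldt--Shnidman \cite{LS} treat $0<t\leq k-1$, for unramified $\chi$ and odd $D$ under the Heegner hypothesis. Liu \cite{Liu4} recently proved a formula with arbitrary ramification on compact Shimura curves over totally real fields, again under the condition $t\leq k-1$ at every infinite place. The range $t\geq k$ is left open in \cite[\S1.5]{LS}.

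The use of diagonal cycles in this range is suggested there, following the Euler system of Castella--Do \cite{CD}. Heights of diagonal cycles are the subject of the Gross--Kudla conjecture \cite{GK}, studied in weight two in \cite{YZZ3}. We do not use any case of that conjecture.

\subsection{The Beilinson--Bloch conjecture}
The cycles lie in a part of $X$ whose $L$-function is $L(f,\chi,s)$ (Remark \ref{rem:motive}). Hence the following immediate consequence of Theorem \ref{thm:intro} is an instance of the Beilinson--Bloch conjecture.

\begin{corollary}
Let $(f,\chi)$ be self-dual with $t\geq k$. If $L(f,\chi,s)$ has a simple zero at $s=k+t$, then some $\Delta_{\xi,\phi}$ is non-zero in $\CH^{k+t}(X)_0\otimes\C$.
\end{corollary}

\subsection{Strategy of proof}
There are four steps. First, we show that heights of Hecke translates of the diagonal depend only on the cohomology classes of the correspondences. Second, we express these heights, in every weight, as the arithmetic intersection of two \emph{divisors} on the modular curve. For Gross--Schoen cycles, a reduction to divisors goes back to Zhang \cite{Zh2}.

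Third, we identify each divisor with a derivative, at a CM point, of Kudla's generating series of special divisors. To do so we embed the curve in a Picard modular threefold, whose Albanese variety is too small to support the difference. In weight two this identity is close to Liu's doubling formula for CM data \cite[\S1.2]{Liu3}.

Fourth, we restrict the derivative of an incoherent Eisenstein series on $\U(2,2)$ to two subgroups. On $\U(1,1)\times\U(1,1)$ it computes intersections of special divisors, by Liu's arithmetic inner product formula in weight two \cite{Liu2}. On the product of two copies of the definite group $\U(2)$ it computes $L'(f,\chi,k+t)$. The two subgroups share a torus, and integrating over it gives the formula. Xue \cite{Xue} has used arithmetic theta lifts in a related way for $\U(2)\times\U(3)$.

\subsection{Assumptions}
We assume no conjecture on Chow groups, and we do not divide by the kernel of the height pairing. Local heights at finite places are Beilinson's $\ell$-adic ones. The theorem shows that the total height is independent of the choices of $\ell$.

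The height of the unnormalized diagonal also involves a toric period on $B$ (Theorem \ref{thm:main}). By Waldspurger's formula, this period accounts for the auxiliary central value anticipated in \cite{LS}. We make it non-zero by an elementary argument and divide it out in the definition of $\Delta_{\xi,\phi}$.

One would like to move the cycle to $W_{2k-2}\times A^{2t}$, with $A$ a CM elliptic curve. That would require the correspondences between $W_r$ and $A^{r+1}$ predicted by the Tate conjecture \cite{BDP}, and we do not construct them. We also do not treat forms of weight one.

\subsection{Notations and conventions}
Cycles have complex coefficients. We put
\[
r_0=2k-2,\qquad r_1=k+t-2,\qquad r_2=t-k,
\]
so that $r_1=r_0+r_2$ and $r_1+r_2=2t-2$. The quadratic character of $K$ is $\epsilon_K$, and $K^1$ is the norm one torus. We write $\pi$ for the unitary automorphic representation of $f$. From now on $\chi$ is unitary, and $K\subset\C$ is chosen so that $\chi_\infty(z)=(z/|z|)^{2t}$. Thus $L(f,\chi,s+k+t)=L(s+\frac12,\pi_K\otimes\chi)$. For an anisotropic torus $T$, the quotient $[T]=T(\Q)\backslash T(\A)$ has volume one.

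\subsection{Outline}
Section \ref{s:theta} fixes the automorphic data and Section \ref{s:height} recalls heights. Sections \ref{s:cycles} to \ref{s:L} carry out the four steps. Section \ref{s:final} defines $\Delta_{\xi,\phi}$ and proves Theorem \ref{thm:intro}.

\section{Theta series}\label{s:theta}

\subsection{The quaternion algebra}
We use the theorem of Tunnell and Saito \cite[Thm.~1.3]{YZZ}. For each place $v$, there is exactly one quaternion algebra $B_v\supset K_v$ to which $\pi_v$ has a transfer $\pi^B_v$ with $(\pi_v^B\otimes\chi_v)_{K_v^\times}\neq0$. Since the root number is $-1$, an odd number of the $B_v$ are division algebras. Since $t\geq k$, the archimedean one is not. So there is a definite quaternion algebra $B/\Q$ with completion $B_p$ at every prime $p$.

Write $B=B_1\oplus B_2$ with $B_1=K$ and $B_2=Kj$. Fix a prime $q\geq7$, inert in $K$, at which $\pi$ and $\chi$ are unramified and $\Nm(j)$ is a unit. We regard $B$ as a hermitian plane over $K$, acting on the left, with the form $q\Nm$. Its unitary group is
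\[
G=\{(z,b)\in K^\times\times B^\times:\Nm z=\Nm b\}/\mathbb G_m,\qquad (z,b)x=zxb^{-1}.
\]
It contains $T=T_1\times T_2$, where $T_i=\U(B_i)=K^1$. Let $\cA$ be the space of functions $(z,b)\mapsto\chi(z)\xi(b)$ on $G(\A)$, with $\xi\in\pi^B$. It is a direct sum of tempered representations with standard $L$-function $L(s,\pi_K\otimes\chi)$.

\begin{lemma}\label{lem:psi}
There are unitary Hecke characters $\psi_1,\psi_2$ with $\psi_1\psi_2=\chi$ such that:
\begin{enumerate}
\item $\psi_{i,\infty}(z)=(z/|z|)^{r_i+1}$;
\item $\psi_{1,q}$ is tamely ramified and has order $q+1$ on $K_q^1$;
\item the period $\mathcal P(\xi)=\int_{[T]}\xi(a_1,a_2)\psi_1(a_1)^{-1}\psi_2(a_2)^{-1}\,da$ is non-zero on $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in K^\times$, the element $(z,b)$ is $(z/b,z/\bar b)\in T$. Let $\nu$ be a character of $K_q^1$ of order $q+1$. Choose $0\neq\xi\in\pi^B$ on which $K_\infty^\times$ acts by $(b/|b|)^{-r_0}$ and $K_q^\times$ acts by $\chi_q(b)^{-1}\nu(\bar b/b)$. This is possible because $\pi^B_\infty$ has highest weight $r_0$ and $\pi_q$ is a principal series. By weak approximation, we may translate $\xi$ away from $q\infty$ so that $\xi(1)\neq0$.

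The resulting function on $[T]$ has a non-zero Fourier coefficient, say at $(\mu_1,\mu_2)$. By construction $\mu_{i,\infty}(a)=a^{r_i+1}$, $\mu_{1,q}=\nu$, and $\mu_1\mu_2=\chi$ on $K^1(\A)$. Extend $\mu_1$ to a unitary Hecke character $\psi_1$. After a twist by a character factoring through the norm, it satisfies (1) and (2). Put $\psi_2=\chi/\psi_1$.
\end{proof}

Let $\pi_i$ be the automorphic induction of $\psi_i$. Writing $c$ for the conjugation of $K$, we have
\begin{equation}\label{triple}
L(s,\pi\times\pi_1\times\pi_2)=L(s,\pi_K\otimes\chi)\,L(s,\pi_K\otimes\psi_1\psi_2^c).
\end{equation}
We have $\mu_1\neq\mu_2$ at $q$ and $\mu_1\neq\mu_2^{-1}$ at $\infty$. Hence $\pi_1$ and $\pi_2$ have different adjoint lifts.

\subsection{CM forms}
Let $\cG\subset\GL_2(\A_f)$ consist of the elements whose determinant is a norm from $K$. Levels $N$ will always be divisible by $qD$ and be products of two coprime integers $\geq3$. Over $K$, the modular curve of full level $N$ splits into two parts. We let $Y=Y_N$ be the part uniformized by $\mathcal H\times\cG$, where $\mathcal H$ is the upper half-plane. The group $\cG$ acts over $K$ on the tower of the $Y_N$. Let $\bar Y$ be the compactification, $\cL$ the Hodge bundle, and $d=\deg\cL$. The Chern form of $\cL$ is $c_1(\cL)=dx\,dy/4\pi y^2$, and $d\nu=c_1(\cL)/d$ is a probability measure.

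Put $\cS_i=\cS(B_i(\A_f))$ and $\cS=\cS_1\otimes\cS_2=\cS(B(\A_f))$, with $L^2$-products for the self-dual measures. The Weil representation $\omega$ of $\SL_2\times T_i$ extends to the pairs $(\gamma,z)\in\GL_2\times K^\times$ with $\det\gamma=\Nm z$. Identify $B_i\otimes\R$ isometrically with $\C$, and let $\phi_\infty(x)=x^{r_i+1}e^{-2\pi|x|^2}$. For $\phi\in\cS_i$, Hecke's theta series
\[
F_i(\phi)(\gamma)=\int_{[T_i]}\sum_{x\in B_i}\omega(\gamma,az)(\phi\otimes\phi_\infty)(x)\,\psi_i(az)\,da
\]
is a holomorphic cusp form of weight $r_i+2$ on the tower. These forms make up an irreducible constituent $\vartheta_i$ of $\pi_i|_\cG$ \cite[\S1]{JL}. It has multiplicity one in the interior cohomology $H^1_!(Y,\Sym^{r_i})$ of the tower \cite{LL}; its antiholomorphic copy lives on the other part of the modular curve. We fix $0\neq f_i\in\vartheta_i$ with algebraic Fourier coefficients, and put $(f_i,f_i)=\int_Yy^{r_i+2}|f_i|^2d\nu$.

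\subsection{A test vector at $q$}
Since $T_i(\Q_q)$ is compact, we regard $\vartheta_{i,q}$ as a subspace of $\cS(B_{i,q})$. It is compactly induced from a cuspidal representation $\rho_i$ of $\GL_2(\F_q)$, inflated to $\Q_q^\times\GL_2(\Z_q)$; this is why we scaled the hermitian form by $q$. We have $\rho_2\simeq\bar\rho_1$, and $\vartheta_{i,q}$ induces to $\pi_{i,q}$.

Call $A\in\End(\rho_i)=\rho_i\otimes\bar\rho_i$ \emph{cuspidal} if its conjugates under each unipotent radical of $\GL_2(\F_q)$ sum to zero. Say that a $\cG_q$-invariant sesquilinear form on $\vartheta_{1,q}\otimes\vartheta_{2,q}$ has \emph{type $\pi$} if, in each variable, it factors through a direct sum of constituents of $\pi_q^\vee|_{\cG_q}$. Any sesquilinear form can be evaluated on $\End(\rho_1)\otimes\End(\rho_2)$.

\begin{lemma}\label{lem:test}
There are cuspidal elements $A_i\in\End(\rho_i)$ such that every form of type $\pi$ vanishing on $A_1\otimes A_2$ is zero.
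\end{lemma}

\begin{proof}
On a unipotent radical, $\rho_1$ is the sum of the $q-1$ non-trivial characters. So the unipotent invariants of $\End(\rho_1)$ form the regular representation of $\F_q^\times$. The non-cuspidal part of $\End(\rho_1)$ therefore has dimension at most $(q-3)(q+1)/2+2q<(q-1)^2$. Choose a cuspidal $A_1\neq0$ and let $A_2=\bar A_1$.

By Frobenius reciprocity and uniqueness of trilinear forms \cite{Pr}, the space $\Hom_{\cG_q}(\vartheta_{1,q}\otimes\vartheta_{2,q},\pi_q^\vee)$ has dimension at most one. So the forms of type $\pi$ span at most a line. We obtain one by integrating the compactly supported matrix coefficients of $\vartheta_{1,q}\otimes\vartheta_{2,q}$, modulo the center, against the character of $\pi_q$. The vectors of $\pi_q$ of principal level $q$ form the permutation representation on $\mathbb P^1(\F_q)$. Hence the value of this form on $A_1\otimes A_2$ is a positive multiple of
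\[
\sum_{\gamma\in\GL_2(\F_q)}\#\mathbb P^1(\F_q)^\gamma\cdot|\Tr(\rho_1(\gamma)A_1)|^2.
\]
A Borel subgroup acts irreducibly on $\rho_1$, so its image spans $\End(\rho_1)$. Therefore the sum is positive.
\end{proof}

\subsection{Zeta integrals}\label{ss:zeta}
Fix a product Haar measure on $G(\A)$. We give volume one to $G(\R)$ and to almost all $G(\Z_p)$, and rational volume to compact open subgroups. It defines a Petersson product on $\cA$. For a large finite set of primes $\Sigma$, put
\begin{equation}\label{zeta}
\cZ(\xi,\phi;\xi',\phi')=\prod_{p\in\Sigma}\frac{L_p(1,\epsilon_K)\zeta_p(2)}{L_p(\frac12,\pi_K\otimes\chi)}
\int_{G(\Q_\Sigma)}\langle\omega(g)\phi,\phi'\rangle\langle g\xi,\xi'\rangle\,dg,
\end{equation}
and write $\cZ(\xi,\phi)=\cZ(\xi,\phi;\xi,\phi)$. The integral converges by temperedness, and $\cZ$ is independent of $\Sigma$ by the unramified doubling computation \cite{Ya}.

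Let $\gamma\in\cG$ act on $\cS$ by $\chi(z)\omega(\gamma,z)$, so that $F_1\otimes F_2\colon\cS\to\vartheta_1\otimes\vartheta_2$ is equivariant. The local Shimizu correspondence \cite{Sh}, \cite[\S8]{GT} gives
\begin{equation}\label{shimizu}
\big(\cS(B_p)\otimes(\chi_p\boxtimes\pi_p^B)\big)_{G(\Q_p)}\simeq\pi_p^\vee\otimes(\pi_p^B\otimes\chi_p)_{K_p^\times}.
\end{equation}
So $\cZ$ has type $\pi$ in the variables $\phi_q,\phi_q'$. The space \eqref{shimizu} is non-zero by the choice of $B$. Similitudes permute the $G(\Q_p)$-constituents of $\chi_p\boxtimes\pi_p^B$ transitively, so each constituent has a non-zero theta lift. For tempered representations this implies that the local integral is non-zero \cite[\S11]{GQT}, and it is positive semi-definite \cite[Thm.~A.5]{HLS}. Thus every non-zero $G(\A_f)$-subrepresentation of $\cA$ contains a $\xi$ with $\cZ(\xi,\phi)>0$ for some $\phi$.

\section{Heights}\label{s:height}

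We follow Beilinson \cite{Be}. For each prime $p$, fix a prime $\ell\neq p$ and an isomorphism $\bar\Q_\ell\simeq\C$. At places above $p$ we use $\bar\Q_\ell$-cohomology and suppress Tate twists.

Let $M$ be smooth and projective of dimension $m$ over a number field $F$. A cycle is \emph{admissible} if, for every finite place $v$, its class vanishes in the cohomology of $M$ over the maximal unramified extension of $F_v$. Let $\alpha,\beta$ be disjoint admissible cycles whose codimensions $a,b$ add up to $m+1$. Put
\[
(\alpha\cdot\beta)=\frac1{[F:\Q]}\Big(\sum_{v\nmid\infty}(\alpha\cdot\beta)_v\log\Nm v+\sum_{F\hookrightarrow\C}\frac12\int_{M(\C)}g_\alpha*g_\beta\Big).
\]
Here $(\alpha\cdot\beta)_v$ is the linking number, and $g_\alpha,g_\beta$ are Green currents of curvature zero \cite{GS}. The pairing respects rational equivalence. Correspondences preserve admissibility and are adjoint to their transposes. When $a=b$ we set
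\[
\langle\alpha,\beta\rangle^{\BB}=(-1)^a(\alpha\cdot\bar\beta),
\]
where the bar conjugates coefficients. On a curve, $-(\alpha\cdot\beta)$ is the bilinear N\'eron--Tate pairing $\langle\alpha,\beta\rangle^{\NT}$.

We compute linking numbers as follows. Let $O$ be the strict henselization at $v$, and let $\cM/O$ be any proper flat model, with special fiber $\cM_s$. Suppose that the class of $\alpha$ lifts to a class $\hat\alpha\in H^{2a}_{|\alpha|\cup\cM_s}(\cM)$ whose image in $H^{2a}(\cM)$ is zero, and likewise for $\beta$. Then
\begin{equation}\label{link}
(\alpha\cdot\beta)_v=\Tr(\hat\alpha\cup\hat\beta),\qquad
\Tr\colon H^{2m+2}_{\cM_s}(\cM)\to H^2_s(\operatorname{Spec}O)=\bar\Q_\ell,
\end{equation}
where $\Tr$ is the trace of a flat morphism \cite[XVIII, 2.9]{SGA}. Indeed, $\hat\alpha$ is the coboundary of a class on the complement of $|\alpha|$ in the generic fiber. The linking number is by definition the valuation of the pairing of that class with $\beta$.

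\section{Diagonal cycles}\label{s:cycles}

\subsection{Kuga--Sato varieties}
Let $E\to Y$ be the universal elliptic curve, and let $W_r\to\bar Y$ be Deligne's smooth compactification of $E^r$. For $r>0$, let $\epsilon$ be Scholl's projector \cite{Sc}, a linear combination of automorphisms. For $r=0$, let $\epsilon$ be the projector onto $h^1(\bar Y)$ defined by the average of the cusps of each geometric component. In both cases $\epsilon H^*(W_r)=H^1_!(Y,\Sym^r)$, in degree $r+1$.

\begin{lemma}\label{lem:cusp}
For $M$ smooth and projective, $\epsilon$ kills every cycle class on $W_r\times M$ supported over the cusps. In particular, $\iota^*\circ\epsilon=0$ for every morphism $\iota\colon M\to W_r$ into a cuspidal fiber.
\end{lemma}

\begin{proof}
For $r=0$ this is the Manin--Drinfeld theorem. For $r>0$, Scholl's analysis of the boundary gives an exact triangle of Voevodsky motives \cite[\S3]{Wi}
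\[
M_{\rm gm}(\text{cusps})(r+1)[r+1]\to M_{\rm gm}(E^r)^\epsilon\to M_{\rm gm}(W_r)^\epsilon\to M_{\rm gm}(\text{cusps})(r+1)[r+2].
\]
So the kernel of $\epsilon\CH^n(W_r\times M)\to\CH^n(E^r\times M)$ is a quotient of the motivic cohomology of $\text{cusps}\times M$ in degree $2n-r-2$ and weight $n-r-1$. This vanishes because the degree exceeds twice the weight. For the last assertion, apply the first to the graph of $\iota$.
\end{proof}

By a \emph{Hecke correspondence} on $W_r$ we mean a linear combination of cycles $\epsilon\circ\bar\Gamma\circ\epsilon$, where $\Gamma$ is the graph of the $r$-th power of the universal isogeny over a connected Hecke curve. By Lemma \ref{lem:cusp}, identities between them can be checked over $Y$. Hence they are closed under composition, and $\cG$ acts on the tower of motives $(W_r,\epsilon)$. We normalize this action to agree with right translation on unitary automorphic forms.

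\subsection{Cycles}
Let $0\leq n\leq r_2$ and $r=r_1+r_2-2n$. Contracting $n$ pairs of factors gives a morphism of relative Chow motives over $Y$,
\[
C_r\colon\Sym^{r_1}h^1(E)\otimes\Sym^{r_2}h^1(E)\to\Sym^rh^1(E)(-n).
\]
The Clebsch--Gordan identities hold for these motives \cite{An}. So there are non-zero rational numbers $\lambda_r$ with
\begin{equation}\label{CG}
C_rC_r^t=(-1)^n\lambda_r,\qquad\sum_r(-1)^n\lambda_r^{-1}C_r^tC_r=1.
\end{equation}
For $r=r_0$, the cycle $C_r$ is the symmetrized diagonal of $E^{r_1}=E^{r_0}\times_YE^{r_2}$. Its self-intersection in a fiber is $(-1)^{r_1}(r_1+1)$. Taking traces in \eqref{CG} gives
\[
\lambda_{r_0}=\frac{r_1+1}{r_0+1}=\frac{k+t-1}{2k-1}.
\]

Let $\Delta_r$ be the image under $\epsilon\times\epsilon\times\epsilon$ of the closure of $C_r$ in $W_r\times W_{r_1}\times W_{r_2}$. These are the generalized diagonal cycles of Darmon--Rotger \cite{DR}. The projected cohomology lies in the middle degree and satisfies weight-monodromy \cite{Ca}. Its central twist thus has no local Galois cohomology, so $\Delta_r$ is admissible.

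\subsection{Hecke operators}

\begin{proposition}\label{prop:hecke}
Let $\beta_0,\beta_1,\beta_2$ be Hecke correspondences on the three factors. If one of them is homologically trivial, then $((\beta_0\times\beta_1\times\beta_2)\Delta_r\cdot\Delta_r)=0$.
\end{proposition}

\begin{proof}
The argument is symmetric in the three factors, so say that $\beta_0$ is homologically trivial. By adjunction, the pairing is $(\beta_0\cdot\gamma)$, where $\gamma$ is the $(\epsilon\times\epsilon)$-invariant cycle on $W_r\times W_r$ obtained by composing $\beta_1\times\beta_2$ with $\Delta_r$ on both sides.

By Lemma \ref{lem:cusp}, we can compute $\gamma$ over $Y\times Y$, by intersecting the Hecke curves of $\beta_1$ and $\beta_2$. Their refined intersection is a zero-cycle, each point of which comes with two isogenies $x_1,x_2\colon E'\to E''$. That point contributes the contraction of $x_1^{\otimes r_1}\otimes x_2^{\otimes r_2}$ to a morphism between the $r$-th symmetric powers.

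We claim that this morphism is a combination of powers $x^{\otimes r}$ of isogenies. This is clear if $x_1$ and $x_2$ are proportional. Otherwise $E'$ has CM by a field $K'$, and the morphism is $x_1^{\otimes r}$ composed with an endomorphism that is scalar on each $K'^\times$-eigenspace of $\Sym^rh^1(E')$. The $r+1$ eigencharacters are distinct, so this endomorphism is a combination of the $a^{\otimes r}$ with $a\in K'^\times$. This proves the claim.

It remains to pair $\beta_0$ with the projected graph $z(x)$ of one such $x^{\otimes r}$. The isogeny $x$ is a point of a complete Hecke curve $M$, and $z$ is a correspondence from $M$ to $W_r\times W_r$. It kills any cusp $\infty$ of $M$, by Lemma \ref{lem:cusp}. Hence
\[
(\beta_0\cdot z(x))=-\langle z^t\beta_0,x-\infty\rangle^{\NT}.
\]
The Abel--Jacobi class of $\beta_0$ vanishes, because $\epsilon\times\epsilon$ kills odd cohomology. So $z^t\beta_0$ is zero in the Jacobian of $M$ tensored with $\C$.
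\end{proof}

For a cusp form $F$ of weight $r+2$, let $\Omega(F)$ be the associated holomorphic $(r+1)$-form on $W_r$. We scale it by a constant so that the fiber integral of $(\sqrt{-1})^{(r+1)^2}\Omega(F)\wedge\overline{\Omega(F')}$ is
\begin{equation}\label{mu}
\mu(F,F')=c_r\,y^{r+2}F\bar F'\,c_1(\cL),\qquad c_r=2(4\pi)^{r+1}/r!.
\end{equation}
The squared norm of $\Omega(f_i)$ is then $n_i=d\,c_{r_i}(f_i,f_i)$.

Let $F\in\vartheta_i$ have level $N$. By irreducibility and multiplicity one, the Hecke algebra of $\cG$ provides a Hecke correspondence $b_i(F)$, defined over $K$, with class
\[
\Omega(F)\boxtimes\overline{\Omega(f_i)}\Big/\int\overline{\Omega(f_i)}\wedge\Omega(f_i).
\]
We choose it linearly in $F$, and let it act from its first factor to its second. For $w=\sum F\otimes F'\in\vartheta_1\otimes\vartheta_2$, put
\[
\Delta_r(w)=\sum(1\times b_1(F)\times b_2(F'))\Delta_r.
\]
We use the same notation for $w\in\cS$, through $F_1\otimes F_2$. Let $e_f$ be a Hecke correspondence on $W_{r_0}$ that induces the projector onto the $\pi^\vee$-part of cohomology, and define
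\begin{equation}\label{h}
\fh(w,w')=\frac{n_1n_2}{d\,\lambda_{r_0}}\,\langle e_f\Delta_{r_0}(w),e_f\Delta_{r_0}(w')\rangle^{\BB}.
\end{equation}

\begin{corollary}\label{cor:type}
The form $\fh$ is independent of $N$ and of the choices of $b_i$ and $e_f$. It is $\cG$-invariant, and has type $\pi$ in the variables at $q$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:hecke} gives independence of $b_i$ and $e_f$. Under a change of level of degree $\delta$, the cycle $\Delta_{r_0}(w)$ becomes $\delta^{-2}$ times its pullback. Its height is divided by $\delta$, while $n_1n_2/d$ is multiplied by $\delta$.

Since $C_r$ is equivariant, translating $w$ amounts to translating $\Delta_r(w)$ in the first factor. This gives invariance. Finally, if a Hecke operator at $q$ kills $\pi_q^\vee$, then its composite with $e_f$ is homologically trivial. By Proposition \ref{prop:hecke}, that operator kills $\fh$ in each variable.
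\end{proof}

\begin{remark}\label{rem:motive}
The image of $b_i(F)$ in cohomology lies in the line spanned by $\overline{\Omega(f_i)}$. This line is cut out by a correspondence over $K$, so it is one of the two Hecke characters in the motive of $f_i$. The product of the two lines has Hodge type $(0,2t)$. Thus $e_f\Delta_{r_0}(w)$ belongs to the first factor of \eqref{triple}.
\end{remark}

\subsection{Passage to the fiber product}
Let $W'$ be a resolution of $W_{r_1}\times_{\bar Y}W_{r_2}$ that is unchanged over $Y$ and is equivariant for the automorphisms in Scholl's projectors. Let $p_i$ be the map from $W'\times W_{r_1}\times W_{r_2}$ to $W_{r_i}\times W_{r_i}$. For $w=\sum F\otimes F'$, put
\[
\Gamma(w)=\sum p_1^*b_1(F)\cdot p_2^*b_2(F').
\]

\begin{lemma}\label{lem:Gamma}
If $\Gamma(w)$ and $\Gamma(w')$ are admissible, then
\[
\langle\Gamma(w),\Gamma(w')\rangle^{\BB}=\sum_r\lambda_r^{-1}\langle\Delta_r(w),\Delta_r(w')\rangle^{\BB}.
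\]
\end{lemma}

\begin{proof}
Extend $C_r$ to a correspondence from $W'$ to $W_r$ by taking the closure and applying $\epsilon$. Then $C_r\Gamma(w)=\Delta_r(w)$. Let $e$ be the projector on $W'$ given by Scholl's projectors for those $r_i$ that are positive. It fixes $\Gamma(w)$.

By \eqref{CG}, the correspondence $e-\sum(-1)^n\lambda_r^{-1}C_r^tC_r$ is a sum of cycles lying over a cusp in one of the two variables. Each is pushed forward along a map $\iota$ from a smooth projective variety to a cuspidal fiber of $W'$. Lemma \ref{lem:cusp}, applied to $b_1$, gives $\iota^*\Gamma(w)=\iota^*\Gamma(w')=0$. By adjunction these cycles contribute nothing. The sign $(-1)^n$ is absorbed by the change of codimension.
\end{proof}

\section{Special divisors}\label{s:div}

For $F,F'\in\vartheta_i$, the product $b_i(F)\cdot\overline{b_i(F')}$ is a zero-cycle on $W_{r_i}\times W_{r_i}$. Let $\mathrm{pr}$ be the map to $\bar Y$ through the first factor, and define the divisor
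\begin{equation}\label{P}
P_i(F,F')=(-1)^{r_i+1}n_i\,\mathrm{pr}_*\big(b_i(F)\cdot\overline{b_i(F')}\big).
\end{equation}
The same operations applied to differential forms produce $\mu(F,F')$. In this section we determine the class of $P_i(F,F')$ in $\Pic(Y_\C)\otimes\C$. By Manin--Drinfeld, this group is the Jacobian of $\bar Y$ tensored with $\C$.

\subsection{The generating series}
Let $V=K\otimes\Q^2$ be the split hermitian plane, so that $\U(V)=\{z^{-1}\gamma:\det\gamma=\Nm z\}$. Let $L$ be a positive definite hermitian plane. We let $V'$ be $V$ or $V\oplus L$, of dimension $n$. Its Shimura variety $S$ is a tower of quotients of the complex $(n-1)$-ball, with tautological bundle $\cL$.

Rescale $B_i$ to be skew-hermitian, and let $B_i^-$ be its negative. Let $\omega$ be the Weil representation of $\U(V')\times T_i$, with the trivial splitting character on the side of $T_i$. For $V'=V$ it restricts to the representation of $\SL_2\times T_i$ used above. The group $G_i=\U(B_i\oplus B_i^-)\simeq\U(1,1)$ contains $T_i\times T_i$ and acts on $\cS(V'(\A))$. A partial Fourier transform \cite[\S1]{HKS} gives an equivariant map $\delta\colon\omega\otimes\bar\omega\to\cS(V'(\A))$ with
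\[
\theta(\delta(\phi\otimes\bar\phi'))=\theta(\phi)\overline{\theta(\phi')},\qquad
\delta(\phi\otimes\bar\phi')(0)=\langle\phi,\phi'\rangle.
\]

For $\varphi\in\cS(V'(\A_f))$, let $Z(g,\varphi)$ be Kudla's generating series of special divisors, with constant term $-\varphi(0)\cL$. We use three facts about it \cite[\S3]{Liu1}.
\begin{itemize}
\item It is a holomorphic automorphic form of weight $n$ on $G_i$, with values in a finite-dimensional subspace of $\Pic(S)\otimes\C$.
\item Its cohomology class is that of the Kudla--Millson form $\theta(g,\varphi\otimes\varphi_{\KM})$ \cite{KuM}.
\item The series for $V\oplus L$ and $\varphi\otimes\varphi_L$ restricts on the curve to $Z(g,\varphi)\theta_L(g,\varphi_L)$.
\end{itemize}

\subsection{The Fock model}
At infinity, $\omega$ is realized on $\C[z_1,\dots,z_n]$, where $\|z^\alpha\|^2=\alpha!$ and $z_n$ belongs to the negative line. Let $\zeta_1,\dots,\zeta_{n-1}$ be the coordinates on the ball. For a suitable splitting character on the side of $\U(V')$, the element $\varphi^+=\sum_{a<n}z_a\,d\zeta_a$ is a relative Lie algebra cocycle, and
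\[
\varphi_{\KM}=\frac1{2\pi\sqrt{-1}}\,\delta(\varphi^+\wedge\overline{\varphi^+}).
\]
See \cite{BMM} for this factorization. The constant is determined by $\varphi_{\KM}(0)=-c_1(\cL)$.

We add coefficients as in Funke--Millson \cite{FM}. The commuting operators $z_1,\dots,z_{n-1},\partial/\partial z_n$ span a representation of $\U(V')(\R)$. Its dual $\cV$ is one of the two $K$-eigenspaces of $V'\otimes_\Q\C$. If $e_1,\dots,e_n$ is the dual basis, then
\[
\mathbf x=z_1e_1+\dots+z_{n-1}e_{n-1}+(\partial/\partial z_n)e_n
\]
is invariant. So for $\phi$ in the finite part of $\omega$, the theta series
\[
\eta_r(\phi)=\theta\big(\phi\otimes\mathbf x^r\varphi^+/\sqrt{r!}\big)
\]
is a closed holomorphic $1$-form on $S$ with values in the local system $\Sym^r\cV$. We give this system the flat hermitian form $\langle v^r,v'^r\rangle=\langle v,v'\rangle^r$.

The contraction of $\mathbf x\otimes\bar{\mathbf x}$ is the action on $\omega\otimes\bar\omega$ of a raising operator $R\in\operatorname{Lie}(G_i)_\C$, which does not depend on $V'$. Hence, for $\varphi=\delta(\phi\otimes\bar\phi')$,
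\begin{equation}\label{KM}
\frac{R^r}{r!}\theta(1,\varphi\otimes\varphi_{\KM})=-\frac{\sqrt{-1}}{2\pi}\langle\eta_r(\phi)\wedge\eta_r(\phi')\rangle.
\end{equation}
For a positive definite space, $\mathbf x$ has no derivative term. In that case
\begin{equation}\label{definite}
\frac{R^r}{r!}(1\otimes\bar1)=\sum_pp\otimes\bar p,
\end{equation}
where $p$ runs over an orthonormal basis of the homogeneous polynomials of degree $r$.

\subsection{Lifting to the Picard group}
We use rational mixed Hodge theory \cite{Sa}, with morphisms tensored with $\C$ and idempotents split. Then $\cV$ is a summand of the weight one variation attached to $V'$. Let $\mathcal U=\Sym^r\cV\boxtimes\Sym^r\bar\cV(r+1)$. Absolute Hodge cohomology fits in an exact sequence
\begin{equation}\label{abs}
0\to\Ext^1(1,H^1(S^2,\mathcal U))\to H^2_{\mathcal H}(S^2,\mathcal U)\to\Hom(1,H^2(S^2,\mathcal U))\to0.
\end{equation}

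For $n=4$, the minimal compactification of the threefold $S$ has finite boundary. So cohomology in degrees $\leq2$ is intersection cohomology, and is pure. For $n=2$, the $\eta_r(\phi)$ are cusp forms. In both cases the class $\frac{\sqrt{-1}}{2\pi}\eta_r(\phi)\boxtimes\overline{\eta_r(\phi')}$ lies in a polarizable Hodge structure. Project it onto the span of the Hodge classes. By semisimplicity, this projection commutes with morphisms of polarizable Hodge structures.

The projected class lifts through \eqref{abs} in a unique way that is equivariant in $\phi$ and in $\phi'$. For $r>0$ the left term of \eqref{abs} is zero, as $H^0(S,\Sym^r\cV)=0$. For $r=0$, on each of its two K\"unneth summands one of the two Hecke actions is through $H^0(S)$, whose eigenvalues do not occur in the $\eta_0(\phi)$. Restricting the lift to the diagonal and contracting gives
\[
D_r(\phi,\phi')\in H^2_{\mathcal H}(S,\C(1))=\Pic(S)\otimes\C.
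\]

\begin{proposition}\label{prop:key}
We have $D_r(\phi,\phi')=-\dfrac{R^r}{r!}Z(1,\delta(\phi\otimes\bar\phi'))$.
\end{proposition}

\begin{proof}
Let $\partial_r(\phi,\phi')$ be the difference of the two sides.

Suppose first that $n=4$. By \eqref{KM}, the contracted cup product is already a combination of Hodge classes, so the projection does not change it. Hence $\partial_r$ is cohomologically trivial. It is an equivariant map to $\Ext^1(1,H^1(S)(1))$, which as a representation of $\U(V')(\A_f)$ is a sum of constituents of $H^1(S,\C)$. These constituents are theta lifts from $\U(1)$, by \cite[Thm.~1.1 and Prop.~4.13]{Liu3}.

Both sides are automorphic under $T_i\times T_i$, so we may decompose $\partial_r$ under the characters of $[T_i\times T_i]$. Fix a prime $p$ split in $K$. A non-zero component would give an invariant trilinear form on three representations of $\GL_4(\Q_p)$, each a space of half-densities on $\mathbb P^3$ twisted by a unitary character.

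There are finitely many orbits on $(\mathbb P^3)^3$. Consider one on which the three lines span a space of dimension $m\leq3$. Take the element of the stabilizer acting by $1$ on that space and by $a$ on a complement. It scales the product of the half-densities by a number of modulus $|a|^{-3(4-m)/2}$, and the densities on the orbit by $|a|^{-m(4-m)}$. Since $m\neq3/2$, the orbit supports no invariant functional. Hence $\partial_r=0$ on the threefold.

Now restrict to the curve, taking data of the form $\phi\otimes\phi_L$ and $\phi'\otimes\phi_L$. There $\mathbf x=\mathbf x_V+\mathbf x_L$, and the coefficient system is the orthogonal sum of the $\Sym^m\cV_V\otimes\Sym^{r-m}\cV_L$. Accordingly $\eta_r$ restricts to $\sum_m\eta_m(\phi)\otimes\theta_{r-m}$, where $\theta_m=\theta(\phi_L\otimes\mathbf x_L^m/\sqrt{m!})$ is a constant vector. By \eqref{definite}, $\|\theta_m\|^2=(R^m\theta_L/m!)(1)$.

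The projections and the unique lifts are compatible with restriction. The pullback formula for $Z$ and the Leibniz rule therefore give, on the curve,
\[
\sum_{m=0}^r\|\theta_{r-m}\|^2\,\partial_m(\phi,\phi')=0.
\]
Choose $\phi_L$ with $\theta_0\neq0$ and use induction on $r$.
\end{proof}

From now on $V'=V$. A pair $(\gamma,z)$ with $\gamma\in\cG$ and $\det\gamma=\Nm z$ determines a component of $Y$ and a component of $S$. At principal level $N$ these are the same quotient of $\mathcal H$. Averaging over the components of either curve amounts to averaging over the id\`ele class of $z$. So integrals against $d\nu$, and heights divided by $d$, may be computed on either curve.

For an automorphic form $\Psi$ on $G_i$, put
\[
\Lambda_i\Psi=\int_{[T_i\times T_i]}\frac{R^{r_i}}{r_i!}\Psi(a,a')\,\psi_i(a/a')\,da\,da'.
\]

\begin{corollary}\label{cor:key}
Let $F=F_i(\phi)$, $F'=F_i(\phi')$ and $\varphi=\delta(\phi\otimes\bar\phi')$. On corresponding components,
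\[
P_i(F,F')=-\Lambda_iZ(\cdot,\varphi),\qquad\mu(F,F')=-\Lambda_i\theta(\cdot,\varphi\otimes\varphi_{\KM}).
\]
\end{corollary}

\begin{proof}
Let $r=r_i$. For $n=2$, the Fock vector in $\eta_r$ is $z_1^{r+1}/\sqrt{r!}$, of squared norm $r+1$. With the right sign for the hermitian form on $V$, it is proportional to $\phi_\infty$, of squared norm $(r+1)!/(2(4\pi)^{r+1})$. The ratio of these norms is $c_r$. So the second identity follows from \eqref{KM} and \eqref{mu}.

The divisor \eqref{P} is obtained by composing $b_i(F)$ with the transpose of $\overline{b_i(F')}$, restricting to the diagonal, and pushing down. The cohomology class of this composite is algebraic, so the Hodge projection fixes it. Its absolute Hodge class over $Y\times Y$ is the equivariant lift; for $r=0$ this uses Manin--Drinfeld. The scalar normalizations agree because the differential forms agree. So the first identity is Proposition \ref{prop:key}, integrated over $[T_i\times T_i]$.
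\end{proof}

\section{Local heights}\label{s:local}

\subsection{The geometric kernel}
Fix factorizable elements $\phi^q=\phi_1^q\otimes\phi_2^q$ and $\phi'^q=\phi_1'^q\otimes\phi_2'^q$ of the prime-to-$q$ part of $\cS$. Let $N_0$ be a level for these functions and for the $f_i$. Let $\Sigma$ contain the divisors of $N_0$ and every prime where the data are ramified.

Let $\mathbb T$ be the spherical Hecke algebra at the split primes outside $\Sigma$. By Chebotarev's theorem, its eigenvalues determine a holomorphic cuspidal representation up to twist by $\epsilon_K$. We choose $\ft\in\mathbb T$ that acts by $1$ on $\pi^\vee$ and by $0$ on every other system of eigenvalues in a finite list. The list consists of the systems in $H^1_!(Y_{N_0},\Sym^r)$ for $r\leq2t-2$, together with those specified in the proofs of Lemma \ref{lem:ss} and Proposition \ref{prop:doubling}. It does not depend on $\ft$.

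Consider the tensor
\[
\mathbf a=(\ft\phi^q\otimes\overline{\ft\phi'^q})\otimes A_1\otimes A_2\in\cS\otimes\bar\cS.
\]
We can write it as a finite sum in two ways:
\begin{equation}\label{twoways}
\mathbf a=\sum w\otimes\bar w'=\sum a_1\otimes a_2.
\end{equation}
In the first sum, $w=\ft\phi^q\otimes w_q$ and $w'=\ft\phi'^q\otimes w_q'$, with $w_q,w_q'\in\rho_1\otimes\rho_2$. The second sum comes from expanding $\ft$ in translations. There $a_i\in\cS_i\otimes\bar\cS_i$ has component $A_i$ at $q$. We work at a level $N$ for all the terms, chosen so that $N/N_0$ has only split prime factors.

Put $\varphi_i=\delta(a_i)$, and write $\theta(g,\varphi_i\otimes\varphi_{\KM})=\kappa(g,\varphi_i)c_1(\cL)$. Since $A_i$ is cuspidal, $\kappa(g,\varphi_i)$ is a cuspidal function on the curve. Let $\square=y^2(\partial_x^2+\partial_y^2)$, and define
\[
\cJ(g_1,g_2)=\sum\Big(-\frac1d\langle Z(g_1,\varphi_1),Z(g_2,\varphi_2)\rangle^{\NT}
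+\frac12\int\square^{-1}\kappa(g_1,\varphi_1)\cdot\kappa(g_2,\varphi_2)\,d\nu\Big).
\]

\begin{theorem}\label{thm:geom}
We have $\fh(\mathbf a)=\Lambda_1\Lambda_2\cJ$.
\end{theorem}

The proof occupies the rest of this section. We will see that the cycles $\Gamma(w)$ and $\Gamma(w')$ are admissible. Then Lemma \ref{lem:Gamma}, Proposition \ref{prop:hecke} and the choice of $\ft$ give
\begin{equation}\label{start}
\fh(\mathbf a)=\frac{(-1)^{r_1+r_2}n_1n_2}{d}\sum\big(\Gamma(w)\cdot\overline{\Gamma(w')}\big).
\end{equation}
Let $F,F'$ run over a basis of the forms of level $N$ in $\vartheta_i$. We move the cycles $b_i(F)$ and $\overline{b_i(F')}$ so that all pullbacks and intersections are proper. We also arrange that the zero-cycles in \eqref{P} lie over $Y$, and over disjoint sets for $i=1$ and $i=2$. Then $\Gamma(w)$ and $\overline{\Gamma(w')}$ are disjoint. At each place we will regroup a fourfold product according to the second sum in \eqref{twoways}. We write $P_i=P_i(a_i)$ and $\mu_i=\mu(a_i)$, extending \eqref{P} and \eqref{mu} linearly.

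\subsection{Archimedean places}
All the cycles are defined over $K$, so one complex embedding suffices. Give $b_i(F)$ a Green form of logarithmic type whose curvature is the product of forms defining its class. The star products give a Green current for $\Gamma(w)$. Its curvature is zero, since it is divisible by holomorphic forms of degree $r_1+r_2+2>\dim W'$.

The star product is associative and commutative \cite[\S2.2]{GS}. Regroup the factors and integrate along the fibers over $Y$. This gives Green functions $u_i$ for $P_i$, of curvature $\mu_i$. By Fubini's theorem, the archimedean part of \eqref{start} is $\frac1{2d}\sum\int_{\bar Y}u_1*u_2$.

The form $\mu_i$ is cuspidal, so $P_i$ has degree zero on each component. Thus $u_i$ is the sum of a harmonic Green function and $\square^{-1}(\mu_i/c_1(\cL))$. The archimedean part of \eqref{start} is therefore that of $\frac1d\sum(P_1\cdot P_2)$, plus
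\begin{equation}\label{energy}
\frac1{2d}\sum\int\square^{-1}(\mu_1/c_1(\cL))\,\mu_2.
\end{equation}

\subsection{Non-archimedean places}
Enlarge the base field, and let $O$ be the strict henselization at a place above $p$. Let $\bar\cY/O$ be the minimal resolution of the Katz--Mazur model \cite{KaM}, which we may assume semistable. Let $\cY$ be the complement of the cusps. The curve $E$ extends to $\cY$, and $W_r$ has a model $\mathcal W_r$, proper and flat over $\bar\cY$ \cite[\S2.2]{Zh}. The special fiber of $\bar\cY$ consists of Igusa curves and of exceptional curves above supersingular points. There are no exceptional curves if $p\nmid N$.

The sheaf $\Sym^r$ is lisse on $\cY$ and tame along the cusps. The vanishing cycle sequence reads
\[
0\to H^1_c(\cY_s,\Sym^r)\to H^1_c(Y_{\bar K},\Sym^r)\to\bigoplus_{\text{nodes }x}\Sym^r_x(-1).
\]
The representation $\vartheta_i$ lifts uniquely to the middle term. Galois acts on it through a Hecke character, which is potentially unramified of weight $r_i+1$. The last term has weight $r_i+2$. Hence $\Omega(F)$ comes from a class $\tilde\Omega(F)\in H^1_c(\cY_s,\Sym^{r_i})$. This lift is equivariant for $\cG$ away from $p$ and for $\SL_2(\Z/N)$. The same applies to the conjugate forms.

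\begin{lemma}\label{lem:ss}
Let $w$ be as in \eqref{twoways}, with image $\sum F\otimes F'$ in $\vartheta_1\otimes\vartheta_2$. If $C$ and $C'$ are exceptional curves above the same supersingular point, then
\[
\sum\tilde\Omega(F)|_C\otimes\tilde\Omega(F')|_{C'}=0.
\]
The same holds for $w'$ and for the conjugates.
\end{lemma}

\begin{proof}
Let $B'$ be the quaternion algebra ramified at $p$ and $\infty$. In the tower of prime-to-$p$ levels, the formal neighborhood of the supersingular locus is $B'^\times\backslash(\mathcal N\times\GL_2(\A_f^p))$, where $\mathcal N$ is a Lubin--Tate space \cite{Ca}. The minimal resolution is canonical, so it is uniformized in the same way. An open subgroup $U_p'\subset B_p'^\times$ acts trivially on the $H^1$ of the exceptional curves of $\mathcal N$. It depends only on the level at $p$.

Regard $C$ and $C'$ as exceptional curves of $\mathcal N$, and fix linear forms on $H^1(C)$ and $H^1(C')$. Restrict $\tilde\Omega(F)$, extended by zero outside $Y$, to the translates of $C$, and apply the linear form. This maps $\vartheta_1$ to automorphic forms on $B'^\times$ of weight $\Sym^{r_1}$ and level $U_p'$ at $p$. The map is equivariant away from $p$, so its image lies in the Jacquet--Langlands transfer of $\pi_1$. The same holds for $\vartheta_2$ and $C'$. If $p$ splits in $K$, then $\pi_{i,p}$ is a principal series and both maps vanish.

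Otherwise $p\mid N_0$. The product of the two maps sends $\phi^q\otimes w_q$ into a fixed finite-dimensional space of forms of weight $\Sym^{r_1}\otimes\Sym^{r_2}$. We put the systems of eigenvalues of these finitely many spaces on our list. Then the image of $w$ is the projection of that product to the transfers of $\pi^\vee$ and $\pi^\vee\otimes\epsilon_K$. This projection is given by trilinear periods. They vanish by the theorem of Harris--Kudla \cite{HK}, because \eqref{triple} vanishes at $s=\frac12$. The same argument applies to $w'$ and, with contragredients, to the conjugates.
\end{proof}

\begin{lemma}\label{lem:flat}
In the same notation, $\sum\tilde\Omega(F)\cup\tilde\Omega(F')=0$ in $H^2_c(\cY_s,\Sym^{r_1}\otimes\Sym^{r_2})$.
\end{lemma}

\begin{proof}
This group is the direct sum of the corresponding groups for the irreducible components. Lemma \ref{lem:ss} handles the exceptional ones. On an Igusa curve the monodromy is open in $\SL_2$ \cite[Ch.~12]{KaM}, so the group vanishes unless $r_1=r_2$. In that case the cup product, divided by the degree in the tower, is an $\SL_2(\A_f^p)$-invariant pairing between $\vartheta_1$ and $\vartheta_2$. It vanishes because $\pi_1$ and $\pi_2$ have different adjoint lifts.
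\end{proof}

By proper base change, the lifts $\tilde\Omega$ give classes on $\mathcal W_{r_i}$. Their external products give a class $\tilde b_i(F)$ on $\mathcal W_{r_i}\times\mathcal W_{r_i}$. On the generic fiber it equals the class of $b_i(F)$. Indeed, both are $(\epsilon\times\epsilon)$-invariant and have the same geometric class, and $\epsilon\times\epsilon$ kills geometric cohomology in lower degrees. By the localization sequences, there is a class $\hat b_i(F)$, supported on $|b_i(F)|$ and the special fiber, that lifts both $\tilde b_i(F)$ and the cycle class of $b_i(F)$.

Choose a proper flat model of $W'$ mapping to $\mathcal W_{r_1}\times_{\bar\cY}\mathcal W_{r_2}$. The products of the $\hat b_i$ give extensions of $\Gamma(w)$ and $\Gamma(w')$, and of their conjugates. By Lemma \ref{lem:flat}, these vanish when supports are forgotten. So the cycles are admissible and \eqref{link} applies.

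Replace $b_i$ by $\hat b_i$ in \eqref{P}, and $\mathrm{pr}_*$ by the trace. We obtain a class of degree two on the regular surface $\bar\cY$, supported on the closure of $P_i$ and the special fiber. By purity it is a divisor $\hat P_i$ extending $P_i$, with $\bar\Q_\ell$-coefficients. Traces are compatible with base change and composition, and are determined on the generic fiber. Hence the local term of \eqref{start} is
\[
\frac1d\sum\hat P_1\cdot\hat P_2.
\]
For a component $C$ of the special fiber, the degree $\deg_C\hat P_i(F,F')$ is a fixed multiple of the cup product on $C$ of the lifts of $\Omega(F)$ and $\overline{\Omega(F')}$.

The intersection matrix $(C\cdot C')$ of the exceptional curves is negative definite. Let $(m_{CC'})$ be its inverse, and put
\[
V_i=\sum_{C,C'}m_{CC'}\deg_C(\hat P_i)\,C'.
\]
Then $\hat P_i-V_i$ has degree zero on the exceptional curves. Its degrees on the Igusa curves depend linearly and $\SL_2(\Z_q)$-equivariantly on $A_i$. Each Igusa curve is stable under a unipotent radical of $\SL_2(\Z_q)$, and under the whole group if $p\neq q$ \cite[Ch.~13]{KaM}. Since $A_i$ is cuspidal, these degrees vanish too.

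So $\hat P_i-V_i$ is N\'eron's extension of $P_i$, and
\[
\hat P_1\cdot\hat P_2=(P_1\cdot P_2)_v+\sum_{C,C'}m_{CC'}\deg_C(\hat P_1)\deg_{C'}(\hat P_2).
\]
Only pairs $C,C'$ above the same supersingular point occur. Sum over the terms of $\mathbf a$ and return to the first expression in \eqref{twoways}. By Lemma \ref{lem:ss}, the last term sums to zero.

We have shown that $\fh(\mathbf a)$ is the sum of $-\frac1d\sum\langle P_1,P_2\rangle^{\NT}$ and \eqref{energy}. Corollary \ref{cor:key} now proves Theorem \ref{thm:geom}.\qed

\section{$L$-functions}\label{s:L}

\subsection{The Eisenstein series}
The group $G^\square=\U(B\oplus B^-)\simeq\U(2,2)$ contains both $G_1\times G_2$ and $G\times G$, and each of these contains $T\times T$. Let $I(s)$ be the normalized induction of $|\det|_K^s$ from the stabilizer of the diagonal. We use the doubling method \cite{HKS,Ya} for both subgroups. It expresses the projection of an Eisenstein series to a cuspidal representation $\Pi$ as
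\begin{equation}\label{doubling}
\frac{L(s+\frac12,\Pi)}{L(2s+1,\epsilon_K)\zeta(2s+2)}\prod_vZ_v^\natural(s).
\end{equation}
At a finite place, the normalized zeta integral $Z_v^\natural(s)$ is an equivariant map from $I_v(s)$ to $\Pi_v\boxtimes\Pi_v^\vee$. It is holomorphic and non-zero at $s=0$, and equals $1$ on unramified data. At infinity we use the zeta integral itself.

Let $\Phi(0)\in I(0)$ be the Siegel--Weil section of $\sum\varphi_1\otimes\varphi_2\in\cS(V(\A_f)^2)$ and of the Gaussian of a \emph{positive definite} plane at infinity. We extend it to the standard section $\Phi(s)$, except at the non-split primes in $\Sigma$. There we use the following lemma. Say that an irreducible representation of $G_1(\Q_p)$ \emph{occurs} if it is a quotient of $\cS(V_p)$. This is automatic if $p$ splits, and for spherical representations outside $\Sigma$.

\begin{lemma}\label{lem:section}
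For non-split $p\in\Sigma$, there is a holomorphic extension $\Phi_p(s)$ such that $Z_p^\natural(s)\Phi_p(s)=O(s^2)$ for every $\Pi_p$ that does not occur. For $p=q$, it can be chosen to generate a supercuspidal representation of $G_1(\Q_q)\times G_2(\Q_q)$.
\end{lemma}

\begin{proof}
Let $U\times U$ be a compact open subgroup fixing the standard section. A representation that does not occur is a quotient of $\cS(V_p^{\rm an})$, where $V_p^{\rm an}$ is the anisotropic plane \cite{HKS}. This space is admissible, so only finitely many such $\Pi_p$ have $U$-fixed vectors.

For each of them, $Z_p^\natural(0)\Phi_p(0)=0$. The map from $I_p(0)$ to the direct sum of these distinct irreducible representations $\Pi_p\boxtimes\Pi_p^\vee$ is onto. So we can cancel all the first derivatives by subtracting $s\Phi_p'(s)$, for a suitable $(U\times U)$-invariant standard section $\Phi_p'$.

Every isotropic vector of $V_q$ is fixed by a unipotent radical of $\SL_2(\Z_q)$. Since $A_i$ is cuspidal, $\delta(A_i)$ and all its $G_i(\Q_q)$-translates vanish on the isotropic cone. Restriction to this cone computes the Jacquet module of $\cS(V_q)$. So $\delta(A_i)$ generates a supercuspidal representation. We may therefore apply the supercuspidal Bernstein projectors to $\Phi_q(s)$ without changing $\Phi_q(0)$ or the property just obtained.
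\end{proof}

Let $E(s)$ be the Eisenstein series of $\Phi(s)$. It is incoherent, so $E(0)=0$ \cite[\S2]{Liu1}. Its restriction to $G_1\times G_2$ is cuspidal in both variables.

\subsection{Restriction to the split groups}

\begin{proposition}\label{prop:split}
On $G_1(\A)\times G_2(\A)$ we have $E'(0)=4\cJ$.
\end{proposition}

\begin{proof}
We first find the non-holomorphic part. Use classical coordinates $\tau_1,\tau_2\in\mathcal H$. Let $E_0(s)$ be the Eisenstein series with the same finite section and the spherical section at infinity. On the open orbit of $G_1(\R)\times G_2(\R)$, the two archimedean sections are
\[
(\tau_1+\tau_2)^{-2}v^s\quad\text{and}\quad v^{s+1},\qquad\text{where }v=y_1y_2/|\tau_1+\tau_2|^2.
\]
Direct differentiation gives
\[
y_1^2\,\partial_{\bar\tau_1}\big((\tau_1+\tau_2)^{-2}v^s\big)
=s\,v^{s+1}\frac{\sqrt{-1}\,(\tau_1+\bar\tau_2)}{2y_2(\tau_1+\tau_2)}
=-\frac s{s+1}\,\partial_{\tau_2}v^{s+1}.
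\]
By density this is an identity of sections. Hence $y_1^2\partial_{\bar\tau_1}E'(0)=-\partial_{\tau_2}E_0(0)$.

Let $\theta_i$ be the theta kernel of weight zero attached to $\varphi_i$ and the Gaussian of $V(\R)$, and write $\kappa_i=\kappa(\cdot,\varphi_i)$. Both are cuspidal on the curve, so all the integrals below converge. The Siegel--Weil formula \cite{Ic} reads $E_0(0)=2\sum\int\theta_1\theta_2\,d\nu$.

For $n=2$ we have $\varphi_{\KM}=-\delta(R(1\otimes\bar1))\,c_1(\cL)$. So $\kappa_i=-2\sqrt{-1}\,\partial_{\tau_i}\theta_i$, where the constant is read off from the term of the zero vector. The Casimir operators of the dual pair agree, so $4y_i^2\partial_{\tau_i}\partial_{\bar\tau_i}\theta_i=\square\theta_i$. It follows that
\[
y_1^2\partial_{\bar\tau_1}E'(0)=-\sqrt{-1}\sum\int\theta_1\kappa_2\,d\nu
=y_1^2\partial_{\bar\tau_1}\Big(2\sum\int\square^{-1}\kappa_1\cdot\kappa_2\,d\nu\Big).
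\]
Thus $E'(0)-2\sum\int\square^{-1}\kappa_1\cdot\kappa_2\,d\nu$ is holomorphic in $\tau_1$, and by symmetry in $\tau_2$. The subtracted term is in the image of $\partial_{\tau_1}$, so it is orthogonal to holomorphic cusp forms. It remains to prove that the holomorphic projection of $E'(0)$ is
\begin{equation}\label{AIPF}
-\frac4d\sum\langle Z(g_1,\varphi_1),Z(g_2,\varphi_2)\rangle^{\NT}.
\end{equation}

Both are cuspidal. We compare their components in a cuspidal representation $\Pi$ generated by holomorphic forms of weight two. Suppose that some $\Pi_p$ does not occur. Then the component of \eqref{AIPF} vanishes by equivariance, and that of $E'(0)$ vanishes by \eqref{doubling} and Lemma \ref{lem:section}.

Suppose that every $\Pi_p$ occurs. Then $\Pi$ has root number $-1$, so the component of $E'(0)$ depends only on $\Phi(0)$. The equality of the two components is then the arithmetic inner product formula for $\U(1,1)$, the main theorem of \cite{Liu2}, which allows arbitrary ramification.
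\end{proof}

\begin{remark}
In that formula the height is relative to $K$ and is multiplied by the Siegel--Weil volume $2/d$ of the level. This gives the factor $4/d$ in \eqref{AIPF}. One can check it on a Fourier coefficient whose index is equivalent to $\operatorname{diag}(1,p)$ at a good inert prime $p$. The coefficient of $E'(0)$ is $2(p-1)\log p$ times that of the nearby coherent series. The latter is twice a mean over the $(p-1)d$ supersingular points.
\end{remark}

\subsection{Restriction to the definite groups}
For a compact open subgroup $U\subset G(\A_f)$, let $\xi_U\in\cA^U$ be the vector with $\langle\xi,\xi_U\rangle=\mathcal P(\xi)$ for all $\xi\in\cA^U$. Put
\[
\cZ_{\mathcal P}(\phi,\phi')=\cZ(\xi_U,\phi;\xi_U,\phi'),
\]
where $U$ fixes $\phi$ and $\phi'$. This does not depend on the choice of such $U$.

\begin{proposition}\label{prop:doubling}
We have $\Lambda_1\Lambda_2E'(0)=\dfrac{L'(f,\chi,k+t)}{L(1,\epsilon_K)\zeta(2)}\,\cZ_{\mathcal P}(\mathbf a)$.
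\end{proposition}

\begin{proof}
Apply the two raising operators to the section, and restrict the resulting Eisenstein series to $G\times G$. The left side is the period of its derivative over $[T\times T]$. The group $G(\R)\times G(\R)$ is the maximal compact subgroup of $G^\square(\R)$ that preserves the line of the Gaussian, so the section is finite under it. Also, $\ft$ commutes with $G$. Hence only finitely many automorphic representations $\sigma'$ of $G$ contribute, in a list independent of $\ft$.

A representation $\sigma'$ with non-zero period has central character $\chi|_{K^1}$. So it comes from $\chi\boxtimes\pi'$, for an automorphic representation $\pi'$ of $B^\times$. By the unramified theta correspondence, $\mathbb T$ acts on the factors $Z_p^\natural(0)$ through the eigenvalues of $\pi'^\vee$. We put these systems on our list.

For $\ft=1$, the product \eqref{doubling} vanishes at $s=0$ by incoherence. So inserting $\ft$ multiplies its derivative by the squared modulus of the eigenvalue of $\ft$. Therefore only the $\sigma'\subset\cA$ survive. For those, $L(\frac12,\sigma')=0$. Their contribution is $L'(\frac12,\sigma')/(L(1,\epsilon_K)\zeta(2))$ times the local integrals at $s=0$, evaluated on $\xi_U$.

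The finite places give $\cZ_{\mathcal P}(\mathbf a)$. By \eqref{definite}, the archimedean section at $s=0$ comes from $\sum p\otimes\bar p$. Here $p$ runs over an orthonormal basis of the $(\psi_1\boxtimes\psi_2)^{-1}$-eigenspace of $T(\R)$ in the Fock space of the compact pair $\U(2)\times\U(2)$. The $\sigma_\infty'^\vee$-isotypic part of that Fock space is the tensor product of two representations of dimension $2k-1$. By Schur orthogonality, the archimedean factor is $(2k-1)/(2k-1)=1$.
\end{proof}

\section{Final formula}\label{s:final}

\begin{theorem}\label{thm:main}
Assume \eqref{hyp}. For all $\phi,\phi'\in\cS$,
\[
\fh(\phi,\phi')=\frac{L'(f,\chi,k+t)}{4L(1,\epsilon_K)\zeta(2)}\,\cZ_{\mathcal P}(\phi,\phi').
\]
\end{theorem}

\begin{proof}
By linearity we may fix $\phi^q$ and $\phi'^q$ as in Section \ref{s:local}. Both sides depend only on the projections of $\phi_q$ and $\phi_q'$ to $\vartheta_{1,q}\otimes\vartheta_{2,q}$. They are forms of type $\pi$ on this space, by Corollary \ref{cor:type} and \eqref{shimizu}. Neither changes when we apply $\ft$ to the arguments.

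By Theorem \ref{thm:geom} and Propositions \ref{prop:split} and \ref{prop:doubling}, the two forms agree on $A_1\otimes A_2$. By Lemma \ref{lem:test}, they are equal.
\end{proof}

We can now define the cycles of the introduction. By Lemma \ref{lem:psi}, we may fix $U$ with $\xi_U\neq0$. Let $\sigma$ be an irreducible summand of the $G(\A_f)$-representation generated by $\xi_U$. Write $\xi\in\sigma$ as a finite sum $\xi=\sum_mc_m\,g_m\xi_U$, with $c_m\in\C$ and $g_m\in G(\A_f)$. For $\phi\in\cS$, let $\phi_\xi$ be the average over $U$ of $\sum_mc_m\,\omega(g_m^{-1})\phi$, and put
\[
\Delta_{\xi,\phi}=e_f\Delta_{r_0}(\phi_\xi)\in\CH^{k+t}(X)_0\otimes\C.
\]
Any choice of the $c_m$, the $g_m$ and the Hecke correspondences is allowed. If $\xi$ and $\phi$ take algebraic values, all coefficients can be taken algebraic.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
The form $\cZ$ is invariant under simultaneous translation of $\xi$ and $\phi$. Hence $\cZ_{\mathcal P}(\phi_\xi,\phi_\xi)=\cZ(\xi,\phi)$. Theorem \ref{thm:main} and \eqref{h} give
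\[
\cZ(\xi,\phi)\,L'(f,\chi,k+t)=4L(1,\epsilon_K)\zeta(2)\,\frac{n_1n_2}{d\,\lambda_{r_0}}\,\langle\Delta_{\xi,\phi},\Delta_{\xi,\phi}\rangle^{\BB}.
\]
The stated constant follows from $L(1,\epsilon_K)=\pi h/(u|D|^{1/2})$, $\zeta(2)=\pi^2/6$, and
\[
\frac{n_1n_2}{d\,\lambda_{r_0}}=\frac{4(4\pi)^{2t}(2k-1)\,d\,(f_1,f_1)(f_2,f_2)}{(k+t-1)!\,(t-k)!}.
\]
Data with $\cZ(\xi,\phi)>0$ exist by Section \ref{ss:zeta}.
\end{proof}

\end{document}
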